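\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prb}{Problem}

\newcommand{\lis}{\mathrm{lis}}
\newcommand{\blk}{\mathrm{blk}}
\newcommand{\seg}{\mathrm{seg}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}

\title{Lower Bounds for Adaptive Estimation of\\ the Longest Increasing Subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a binary vector of length $n$ has at least $\lambda n$ ones, then $O(1/\lambda)$ samples suffice to estimate their number.
Andoni, Nosatzki, Sinha, and Stein [FOCS'22] asked whether a longest increasing subsequence (LIS) of length at least $\lambda n$ can be estimated at essentially the same cost, and they gave a $\lambda^{-o(1)}$-approximation algorithm with running time $n^{o(1)}/\lambda$.
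For adaptive algorithms, no known lower bound excluded a constant-factor approximation with $\polylog(n)/\lambda$ queries.

In this work, we show that LIS estimation is harder than counting.
We first prove that, for fixed $0<\beta<1$ and $\lambda=2^{-(\log n)^\beta}$, every adaptive constant-factor approximation algorithm makes at least $\lambda^{-(2-\beta-o(1))}$ queries, even on permutations.
More generally, an algorithm whose dependence on $n$ is polylogarithmic must depend nearly quadratically on $1/\lambda$, even if its approximation ratio is only $\lambda^{-o(1)}$.
We then prove that, for $\lambda=n^{-c}$ with fixed $0<c<1$, every polylogarithmic approximation requires $n^{\Omega(1/\log\log n)}/\lambda$ queries.
Thus, the factor $n^{o(1)}$ in the known upper bound cannot be removed.
\end{abstract}

\section{Introduction}

Computing the length $\lis(A)$ of a longest increasing subsequence (LIS) of a sequence $A$ of $n$ numbers is a classical problem, solvable in $O(n\log n)$ time~\cite{Fredman}.
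When $A$ is too long to read, we want to estimate $\lis(A)$ from a few of its entries.
This task generalizes sortedness testing~\cite{EKKRV}, and it has been studied in a long line of work on sublinear-time algorithms~\cite{ACCL,ANSS,MS,NV,PRR,RSSS,SS}.
It also serves as a subroutine for approximating the longest common subsequence~\cite{Nosatzki}.

We consider the standard decision version of the task.
\begin{prb}[Gap LIS]
Let $1\le k\le n$ be integers and let $\alpha\ge 1$.
Given query access to a sequence $A$ of $n$ distinct integers, accept with probability at least $2/3$ if $\lis(A)\ge k$, and reject with probability at least $2/3$ if $\lis(A)<k/\alpha$.
\end{prb}
We call $\lambda=k/n$ the \emph{density}, and we denote by $Q(n,k,\alpha)$ the least worst-case number of queries of a randomized adaptive algorithm for this problem.
An \emph{$\alpha$-approximation algorithm} outputs, with probability at least $2/3$, a number that is at most $\lis(A)$ and, provided $\lis(A)\ge\lambda n$, at least $\lis(A)/\alpha$.
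Any such algorithm solves the gap LIS problem.\footnote{If an algorithm has no guarantee at all when $\lis(A)<\lambda n$, we can enforce its promise by appending an increasing run of $\lceil\lambda n\rceil$ small values. It then solves the gap problem for $k=\lfloor\alpha\lceil\lambda n\rceil\rfloor+1$.}

The obvious benchmark is estimating the number of ones in a binary vector of density $\lambda$, for which $\Theta(1/\lambda)$ queries are necessary and sufficient.
Andoni, Nosatzki, Sinha, and Stein~\cite{ANSS} posed as their guiding question whether the LIS can be estimated at essentially this cost.
They pointed out that even a $(1+\epsilon)$-approximation with comparable performance had not been ruled out for $\lambda\le 1/\log n$.
Toward a positive answer, they gave a $\lambda^{-o(1)}$-approximation algorithm with running time $n^{o(1)}/\lambda$.

It is natural to hope that adaptivity reduces the factor $n^{o(1)}$ to $\polylog(n)$.
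Indeed, for constant $\lambda$, the adaptive algorithm of Saks and Seshadhri~\cite{SS} runs in polylogarithmic time, whereas the algorithm of~\cite{ANSS} is nonadaptive.
To our knowledge, the only lower bounds for adaptive algorithms have been the sampling bound $\Omega(1/\lambda)$ and the logarithmic bounds inherited from sortedness testing~\cite{Belovs,Fischer}.
Even their product is consistent with $\polylog(n)/\lambda$ queries.

\subsection{Our Contributions}

In this work, we show that $\polylog(n)/\lambda$ queries do not suffice, and that they fall short by a factor of almost $1/\lambda$ when the density is moderately small.
We first prove a general lower bound with three free parameters, and we then apply it to two ranges of the density.
All logarithms are in base $2$.

\subsubsection{General Lower Bound}

Our hard instances have $h$ levels of recursion.
Each level hides a scale among $g$ possibilities, and a third parameter $b$ controls the gap.

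\begin{theorem}\label{thm:main}
Let $\alpha\ge1$, let $g\ge2$, $h\ge6$, and $b\ge40\alpha h$ be integers, and let $d=\lceil\log(2h+1)\rceil$.
If $k\ge b^{(g+1)h+1}$ and $n/k\ge2(gb)^h$, then
\[
    Q(n,k,\alpha)\ge\frac nk\cdot\frac{(g/2)^h}{(gb)^{2d+2}}.
\]
If in addition $k^2>2\alpha n$, then the bound holds even when the input is a permutation of $\{1,\dots,n\}$.
\end{theorem}

Thus, each level uses up a factor $gb$ of $1/\lambda$ and gains a factor $g/2$ over the sampling bound.
The denominator amounts to the loss of $O(\log h)$ factors of $gb$.

\subsubsection{Applications}

\paragraph{Moderately Small Density.}
When $\log(1/\lambda)$ is much smaller than $\log n$, we can take $g$ much larger than $b$.
This raises the exponent of $1/\lambda$.

\begin{theorem}\label{thm:dense}
For any $0<\beta<1$ and $\gamma,\epsilon>0$, there is a constant $C$ such that the following holds for all sufficiently large $n$.
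If $\lambda=k/n$ satisfies $(\log n)^C\le1/\lambda\le2^{(\log n)^\beta}$ and $1\le\alpha\le(\log n)^\gamma$, then
\[
    Q(n,k,\alpha)\ge(1/\lambda)^{1+\frac{1-\beta}{1+\gamma}-\epsilon},
\]
even on permutations.
\end{theorem}

For constant $\alpha$, the exponent is arbitrarily close to $2-\beta$.
For every polylogarithmic $\alpha$, it is still bounded away from $1$.
We also obtain the following statement for the approximation ratio achieved in~\cite{ANSS}.

\begin{corollary}\label{cor:polylog}
For any fixed $\epsilon>0$, there is no $\lambda^{-o(1)}$-approximation algorithm that makes $\lambda^{-(2-\epsilon)}\cdot\polylog(n)$ queries for all $\lambda=o(1)$.
\end{corollary}

\paragraph{Polynomially Small Density.}
When $\lambda$ is polynomially small, we take $g$ to be a constant and use as many levels as possible.

\begin{theorem}\label{thm:sparse}
Let $m=\min\{k,n/k\}$ be sufficiently large, and let $0\le\log\alpha\le\frac1{15}\sqrt{\log m/\log\log m}$.
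Then
\[
    Q(n,k,\alpha)\ge\frac nk\cdot m^{1/(15\log(\alpha\log m))}.
\]
\end{theorem}

For example, distinguishing $\lis(A)\ge\sqrt n$ from $\lis(A)<\sqrt n/\polylog(n)$ requires $n^{1/2+\Omega(1/\log\log n)}$ queries.

We note that~\cite{ANSS} also asks whether a $(1+\epsilon)$-approximation is possible in time $n^{o(1)}/\lambda$.
We do not decide this, although Theorem~\ref{thm:sparse} shows that the $o(1)$ term would have to be $\Omega(1/\log\log n)$.
Nor do we give an upper bound matching Theorem~\ref{thm:dense}.

\subsection{Related Work}

Saks and Seshadhri~\cite{SS} estimated $\lis(A)$ within an additive error $\delta n$ in time $(1/\delta)^{O(1/\delta)}\polylog(n)$.
For smaller densities, Rubinstein, Seddighin, Song, and Sun~\cite{RSSS}, Mitzenmacher and Seddighin~\cite{MS}, and Newman and Varma~\cite{NV} obtained approximation ratios polynomial in $1/\lambda$.
The authors of~\cite{ANSS} observed that a direct recursion costs $1/\lambda^2$, because there are $1/\lambda$ relevant value ranges and sampling from one of them costs $1/\lambda$.
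They avoided this by sharing samples among the ranges.
Our instances show that such sharing is essentially impossible with polylogarithmic overhead.

The closest lower bound for LIS is due to Newman and Varma~\cite{NV}, who showed that \emph{nonadaptive} estimation within an additive error $\delta n$, for constant $\delta$, requires $(\log n)^{\Omega(\log(1/\delta))}$ queries.
They built on the nonadaptive lower bound of Ben-Eliezer, Canonne, Letzter, and Waingarten~\cite{BCLW} for finding monotone patterns.
Adaptive algorithms break both of these bounds~\cite{BLW,SS}.
From these works and from~\cite{EKKRV,Fischer}, we take the idea of hiding structure at random nested scales, together with the fact that $r$ queries examine at most $r-1$ scales.

Andoni, Krauthgamer, and Onak~\cite{AKO} proved a $2^{\Omega(\log n/\log(\alpha\log n))}$ query lower bound for approximating edit distance by recursively composing random cyclic shifts.
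We also compose random shifts, and the exponent in Theorem~\ref{thm:sparse} has the same form as theirs.
However, their strings are necessarily repetitive.
For permutations, the corresponding distance $n-\lis(A)$ admits a constant-factor approximation with $\polylog(n)\cdot n/(n-\lis(A))$ queries~\cite{ACCL}.
By our results, the analogous bound for $\lis(A)$ itself is false.

\subsection{Technical Overview}

\paragraph{Creating a Gap.}
We first construct a binary matrix whose rows are called \emph{tracks}, and we consider monotone chains of its $1$-cells.
The basic gadget has $b$ lanes stacked vertically and $b$ segments arranged horizontally, and exactly one lane is active in each segment.
In the \emph{straight} version, the active lane is the same in all segments, so a chain can collect all $b$ active pieces.
In the \emph{rotating} version, the active lane moves down cyclically, so a chain can collect at most two.
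After a random cyclic shift, a single segment has the same distribution in both versions.

We stack $g$ families of these gadgets, with segment lengths $b,b^2,\dots,b^g$.
To encode the bit $0$, we make all families rotating.
To encode the bit $1$, we make the family at one random scale straight.
We then recursively replace active and inactive pieces with encodings of $1$ and $0$, respectively.
Each level contributes only an $O(1/b)$ fraction to the value of a $0$-instance, so the gap after $h$ levels is $\Omega(b/h)$.

\paragraph{Reading Whole Columns.}
Suppose that one query reveals an entire column of the matrix.
To learn anything about the bits encoded at a node of the recursion, an algorithm must learn about two of its children that are separated at the hidden scale.
Finding this scale requires learning about roughly $g/2$ children.
We choose the scales independently at different nodes, so finding one gives no hint about another.
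Hence, about $(g/2)^h$ columns are needed, even adaptively.

\paragraph{Making Columns Expensive.}
To turn the matrix into a sequence, we write the cells of each column in random order.
An algorithm can then choose the column of a query, but not its track.
This alone does not force it to pay for whole columns, because it could read a small part of many columns.
To rule this out, we set aside the lowest $d=O(\log h)$ levels of the recursion.
These levels hide each bit above them perfectly until that bit's encoding is hit $2^d$ times.
With high probability, no encoding is hit this often unless the algorithm spends almost $1/\lambda$ queries in the same region.
Therefore, the two costs multiply.

\subsection{Organization}

In Section~\ref{sec:main}, we construct the hard instances and prove Theorem~\ref{thm:main}.
In Section~\ref{sec:applications}, we choose the parameters to derive Theorem~\ref{thm:dense}, Corollary~\ref{cor:polylog}, and Theorem~\ref{thm:sparse}.

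\section{Lower Bound for the Gap LIS Problem}\label{sec:main}

This section is devoted to Theorem~\ref{thm:main}.
We define a random matrix in Section~\ref{sec:matrix} and convert it into a sequence with the required gap in Section~\ref{sec:gap}.
In Section~\ref{sec:queries}, we bound the number of queries using a lemma on column queries (Lemma~\ref{lem:columns}), which we prove in Section~\ref{sec:columns}.

\subsection{Construction and Basic Properties}\label{sec:matrix}

Let
\[
    K=b^{g+1},\qquad B=gb,\qquad D=\{0,\dots,K-1\},\qquad \Lambda=\{1,\dots,g\}\times\{0,\dots,b-1\}.
\]
For a \emph{scale} $j\in\{1,\dots,g\}$ and $c\in D$, we define the \emph{block} and the \emph{segment} of $c$ by
\[
    \blk_j(c)=\lfloor c/b^{j+1}\rfloor,\qquad \seg_j(c)=\lfloor c/b^j\rfloor\bmod b.
\]
We say that $c,c'\in D$ \emph{split at scale $j$} if $\blk_j(c)=\blk_j(c')$ and $\seg_j(c)\ne\seg_j(c')$.
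Equivalently, the most significant base-$b$ digit in which they differ is the coefficient of $b^j$.

We consider the complete $K$-ary tree of height $h$.
Its nodes at depth $i$ are the strings in $D^i$, its root is the empty string $\varnothing$, and the children of $u$ are the strings $uc$ with $c\in D$.
The leaves, ordered lexicographically, are called \emph{columns}.
The strings in $\Lambda^h$ are called \emph{tracks}, and a \emph{cell} is a pair of a column and a track.
There are $N=K^h$ columns and $B^h$ tracks.

Given a bit $z$, Algorithm~\ref{alg:matrix} assigns a bit $X(u,p)$ to each $u\in D^i$ and $p\in\Lambda^i$, for $0\le i\le h$.
All its random choices are independent.
We call $X_u=(X(u,p))_{p\in\Lambda^i}$ the \emph{state} of $u$.
The states of the columns form a binary matrix, whose distribution we denote by $\cM_h(z)$.
Note that the hidden scale $J(u)$ is shared by all $p$, whereas the shifts are not.

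\begin{algorithm}[t!]
\caption{Sampling from $\cM_h(z)$}\label{alg:matrix}
$X(\varnothing,\varnothing)\gets z$\;
\For{$i=0,\dots,h-1$ and $u\in D^i$}{
    Sample the hidden scale $J(u)$ uniformly from $\{1,\dots,g\}$\;
    \For{$p\in\Lambda^i$, $j\in\{1,\dots,g\}$, and $y\in\{0,\dots,b^{g-j}-1\}$}{
        Sample the shift $s(u,p,j,y)$ uniformly from $\{0,\dots,b-1\}$\;
        Set $e\gets0$ if $X(u,p)=1$ and $j=J(u)$, and $e\gets1$ otherwise\;\label{line:e}
        \For{$c\in D$ with $\blk_j(c)=y$ and $t\in\{0,\dots,b-1\}$}{
            Set $X(uc,p(j,t))$ to $1$ if $t+e\cdot\seg_j(c)\equiv s(u,p,j,y)\pmod b$, and to $0$ otherwise\;
        }
    }
}
\Return $(X_x)_{x\in D^h}$\;
\end{algorithm}

For $v\in D^i$ and $p\in\Lambda^i$, the \emph{submatrix} $(v,p)$ consists of the cells whose column begins with $v$ and whose track begins with $p$.
Two properties are immediate from the construction.
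\begin{itemize}
    \itemsep=0pt
    \item[(P1)] The states at depth $i$ have the distribution $\cM_i(z)$. They are independent of the hidden scales and shifts at depths $i$ and larger.
    \item[(P2)] The submatrix $(v,p)$ is generated by Algorithm~\ref{alg:matrix} with height $h-i$, starting from the bit $X(v,p)$. It uses the hidden scales in the subtree of $v$, and shifts that no other submatrix at depth $i$ uses.
\end{itemize}

The \emph{key} of the cell with column $c_1\cdots c_h$ and track $(j_1,t_1)\cdots(j_h,t_h)$ is
\[
    \bigl(j_1,\blk_{j_1}(c_1),t_1,c_1,\ \dots,\ j_h,\blk_{j_h}(c_h),t_h,c_h\bigr).
\]
Distinct cells have distinct keys, and we compare keys lexicographically.
A \emph{chain} is a sequence of cells whose keys are increasing and whose columns are nondecreasing.
In particular, a chain may contain several cells of one column.
A \emph{$1$-cell} is a cell $(x,p)$ with $X(x,p)=1$.

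\begin{lemma}\label{lem:yes}
If $z=1$, then there is a chain that consists of exactly one $1$-cell from each column.
\end{lemma}
\begin{proof}
We use induction on $h$, the case $h=0$ being trivial.
Let $j=J(\varnothing)$, and let $t_c=s(\varnothing,\varnothing,j,\blk_j(c))$ for $c\in D$.
Then $X(c,(j,t_c))=1$, so the submatrix $(c,(j,t_c))$ contains such a chain by (P2) and the induction hypothesis.
Because $t_c$ is constant on each block, the quadruple $(j,\blk_j(c),t_c,c)$ increases with $c$.
Hence, the concatenation of these $K$ chains is a chain.
\end{proof}

\begin{lemma}\label{lem:no}
Suppose $b\ge40h$ and $h\ge1$.
Then every chain has at most $2N$ cells.
If $z=0$, then every chain has at most $9hN/b$ cells that are $1$-cells.
\end{lemma}
\begin{proof}
Fix a chain, and list in order the distinct quadruples $(j,y,t,c)$ with which its keys begin.
This list is lexicographically increasing, and $c$ is nondecreasing along it.
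The cells that share a quadruple form a chain in the submatrix $(c,(j,t))$.

Let $m_j$ be the number of distinct blocks $y$ that occur with scale $j$.
Apart from the first and the last, these blocks lie strictly between the smallest and the largest $c$ that occur with scale $j$.
These open intervals are disjoint for different $j$, because both $j$ and $c$ are nondecreasing along the list.
Since a block of scale $j$ has $b^{j+1}$ elements, we have
\begin{align}
    \sum_{j=1}^g m_jb^{j+1}\le K+2\sum_{j=1}^g b^{j+1}\le4K.\label{eq:blocks}
\end{align}

We first bound the length of the list.
For a fixed pair $(j,y)$, at most $b$ quadruples are the first to have their value of $t$.
Every other quadruple has a larger $c$ than its predecessor, which happens fewer than $K$ times in total.
Thus, the length is at most
\[
    K+b\sum_{j=1}^g m_j\le\Bigl(1+\frac4b\Bigr)K,
\]
where we used~\eqref{eq:blocks} and $b^{j+1}\ge b^2$.

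Next, suppose $z=0$, so that $e=1$ throughout the first level.
For a fixed pair $(j,y)$, both $t$ and $\seg_j(c)$ are nondecreasing along the list.
Hence, the distinct pairs $(t,\seg_j(c))$ that occur have distinct sums.
These sums lie in $\{0,\dots,2b-2\}$, so at most two of them are congruent to $s(\varnothing,\varnothing,j,y)$ modulo $b$.
Each pair accounts for at most $b^j$ quadruples.
Therefore, by~\eqref{eq:blocks}, the number of quadruples with $X(c,(j,t))=1$ is at most $\sum_j2m_jb^j\le8K/b$.

Let $F_i$ be the maximum number of cells in a chain for height $i$.
Let $G_i$ be the maximum number of $1$-cells in a chain, over all outcomes of $\cM_i(0)$.
We have $F_0=1$ and $G_0=0$.
The two counts above hold at every height, and hence (P2) gives
\[
    F_i\le\Bigl(1+\frac4b\Bigr)KF_{i-1},\qquad
    G_i\le\Bigl(1+\frac4b\Bigr)KG_{i-1}+\frac{8K}bF_{i-1}.
\]
By induction, $F_h\le(1+4/b)^hN$ and $G_h\le(8h/b)(1+4/b)^hN$.
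The lemma follows from $(1+4/b)^h\le\exp(1/10)<9/8$.
\end{proof}

\subsection{Length of the LIS}\label{sec:gap}

From now on, we fix parameters as in Theorem~\ref{thm:main}, and we set
\[
    M=\lceil k/N\rceil,\qquad W=\lfloor n/(MN)\rfloor.
\]
The assumptions state that $k\ge bN$ and $n/k\ge2B^h$, and therefore
\begin{align}
    k\le MN\le2k,\qquad W\ge B^h,\qquad \frac n{4k}\le W\le\frac nk.\label{eq:sizes}
\end{align}

We construct a sequence $A$ from a matrix sampled from $\cM_h(z)$.
We arrange $NW$ \emph{slots} from left to right, giving $W$ consecutive slots to each column in order.
We use $W$ \emph{labels}, namely the $B^h$ tracks and $W-B^h$ \emph{dummy} labels.
Independently for each column, and independently of the matrix, we assign the labels to its slots by a uniformly random bijection.
A slot of column $x$ that is labeled with a track $p$ \emph{represents} the cell $(x,p)$.

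Each slot receives an integer \emph{rank}.
A slot that represents a cell has rank $r\ge1$ if that cell has the $r$-th smallest key.
For dummy slots, we distinguish two cases.
\begin{itemize}
    \itemsep=0pt
    \item If $k^2\le2\alpha n$, then a dummy slot with $i$ slots to its left has rank $-i$.
    \item If $k^2>2\alpha n$, then we number the pairs (column, dummy label) by $0,-1,-2,\dots$ in lexicographic order. The rank of a dummy slot is the number of its pair.
\end{itemize}
In both cases the ranks are distinct, and in the second case they form a fixed interval of integers.

We replace each slot of rank $r$ with the values $rM+1,\dots,rM+M$.
They are written in increasing order if the slot represents a $1$-cell, and in decreasing order otherwise.
Finally, we append $n-MNW$ consecutive integers in decreasing order, starting immediately below the smallest value that any slot can receive.
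This defines $A$.
In the second case, $A$ becomes a permutation of $\{1,\dots,n\}$ after we add a fixed constant to all entries.

\begin{lemma}\label{lem:gap}
If $z=1$, then $\lis(A)\ge k$. If $z=0$, then $\lis(A)<k/\alpha$.
\end{lemma}
\begin{proof}
If $z=1$, then the slots representing the chain of Lemma~\ref{lem:yes} give an increasing subsequence of length $MN\ge k$.

Suppose $z=0$, and consider an increasing subsequence.
If it contains an appended entry, then its length is $1<k/\alpha$.
Otherwise, the slots that it meets have increasing ranks from left to right, so the cells represented by them form a chain.
The subsequence takes at most $M$ entries from a slot representing a $1$-cell, and at most one entry from any other slot.
By Lemma~\ref{lem:no}, the number of entries that it takes from non-dummy slots is at most
\[
    2N+M\cdot\frac{9hN}b\le\frac{2k}b+\frac{18hk}b\le\frac k{2\alpha},
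\]
where the first inequality uses $k\ge bN$ and~\eqref{eq:sizes}, and the second uses $b\ge40\alpha h$.

If $k^2\le2\alpha n$, then the subsequence meets at most one dummy slot, and $1<k/(2\alpha)$ because $k\ge b$.
If $k^2>2\alpha n$, then all dummy slots that it meets lie in one column, so their number is at most $W\le n/k<k/(2\alpha)$.
In either case, the total length is less than $k/\alpha$.
\end{proof}

\subsection{Query Complexity}\label{sec:queries}

The \emph{advantage} of an algorithm is the absolute difference between its acceptance probabilities for $z=1$ and for $z=0$.
A \emph{column query} to a matrix specifies a column $x$ and returns its entire state $X_x$.
The following lemma contains all that we need about the distribution of the matrix.

\begin{lemma}\label{lem:columns}
For every height $i\ge1$, the following hold for $\cM_i(z)$.
\begin{itemize}
    \itemsep=0pt
    \item[(a)] Conditioned on any choice of the hidden scales, the joint distribution of the states of fewer than $2^i$ fixed columns does not depend on $z$.
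    \item[(b)] A randomized adaptive algorithm that makes at most $q$ column queries has advantage at most $q(2/g)^i$.
\end{itemize}
\end{lemma}

We first derive Theorem~\ref{thm:main} from this lemma.
A \emph{slot query} returns the label of a slot and, if the slot represents a cell, the bit of that cell.
The answer determines all entries of $A$ in the slot, and the appended entries are fixed.
Hence, it suffices to consider algorithms that make slot queries and never repeat one.

A \emph{region} is a node $v$ at depth $h-d$, and a query is \emph{in} $v$ if its column is a descendant of $v$.
A \emph{group} is a submatrix $(v,p)$ at depth $h-d$, and a query \emph{hits} the group if its slot represents one of the group's cells.
Let
\[
    \theta=\Bigl\lfloor\frac W{2B^{d+1}}\Bigr\rfloor.
\]
Since $h\ge6$, we have $h\ge d+2$, and thus $\theta\ge1$ by~\eqref{eq:sizes}.
A query is \emph{early} if it is among the first $\theta$ queries in its region.
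We say that a run \emph{overflows} if some group is hit by $2^d$ early queries.

\begin{lemma}\label{lem:overflow}
For each $z$, an algorithm that makes at most $WB^h/20$ slot queries overflows with probability at most $1/10$.
\end{lemma}
\begin{proof}
We condition on the matrix and on the random bits of the algorithm, so that only the labels are random.
Given the preceding answers, the label of an early query is uniform among the labels not yet seen in its column.
There are at least $W-\theta\ge W/2$ such labels.
Hence, an early query hits a specified group with conditional probability at most $2B^d/W$, and it hits some group with conditional probability at most $2B^h/W$.

In an overflow, some early query hits a group, and at least $2^d-1\ge2h$ later early queries hit the same group.
Condition on the run up to and including the former query.
Fewer than $\theta$ early queries remain in its region.
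Taking a union bound over their ordinal numbers within the region, the probability that $2h$ of them hit the group is at most
\[
    \binom\theta{2h}\Bigl(\frac{2B^d}W\Bigr)^{2h}\le\Bigl(\frac{2\theta B^d}W\Bigr)^{2h}\le B^{-2h}.
\]
A union bound over the former query now bounds the probability of an overflow by
\[
    \frac{WB^h}{20}\cdot\frac{2B^h}W\cdot B^{-2h}=\frac1{10}.\qedhere
\]
\end{proof}

Next, we simulate slot queries using far fewer column queries.

\begin{lemma}\label{lem:simulation}
An algorithm $\cA$ that makes at most $\theta(g/2)^{h-d}/10$ slot queries has advantage at most $1/5$.
\end{lemma}
\begin{proof}
We construct an algorithm $\cA'$ that makes column queries to $\cM_{h-d}(z)$.
By (P1), we can regard its input as the states $X_v$ of the regions.
The algorithm $\cA'$ itself samples the labels of all slots and the hidden scales $J'$ at depths $h-d$ and larger.
It then runs $\cA$.
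When $\cA$ makes its $(\theta+1)$-st query in a region $v$, the algorithm $\cA'$ reads $X_v$ before answering.

It remains to specify the bit that $\cA'$ returns when a query hits a group $(v,p)$.
By (P2), conditioned on $J'$ and the states of the regions, the groups are independent, and the distribution of the group $(v,p)$ depends only on $J'$ and $X(v,p)$.
Hence, the simulation is exact if we draw the requested bit from its conditional distribution given $J'$, $X(v,p)$, and the bits previously returned from this group.
There are three cases.
\begin{itemize}
    \itemsep=0pt
    \item If the query is not early, then $\cA'$ knows $X(v,p)$ and can draw the bit.
    \item If the query is early and is among the first $2^d-1$ hits of the group, then all these hits lie in fewer than $2^d$ columns. By Lemma~\ref{lem:columns}(a) with height $d$, the conditional distribution does not depend on $X(v,p)$, so $\cA'$ can again draw the bit.
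    \item Otherwise, the run overflows, and $\cA'$ stops and rejects.
\end{itemize}
If there is no overflow, then $\cA'$ returns the output of $\cA$.

For each $z$, the acceptance probability of $\cA'$ is therefore the probability that $\cA$ accepts without overflowing.
Lemma~\ref{lem:overflow} applies because $\theta\le W/2$ and $(g/2)^{h-d}\le B^h$.
Thus, the advantage of $\cA$ exceeds that of $\cA'$ by at most $1/10$.
On the other hand, $\cA'$ makes at most $(g/2)^{h-d}/10$ column queries, so its advantage is at most $1/10$ by Lemma~\ref{lem:columns}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:gap}, an algorithm for the gap LIS problem has advantage at least $1/3$.
By Lemma~\ref{lem:simulation}, its number of queries exceeds
\[
    \frac{\theta(g/2)^{h-d}}{10}
    \ge\frac nk\cdot\frac{(g/2)^{h-d}}{160B^{d+1}}
    \ge\frac nk\cdot\frac{(g/2)^h}{B^{2d+2}},
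\]
where the first inequality uses $\theta\ge W/(4B^{d+1})$ and~\eqref{eq:sizes}, and the second uses $g/2\le B$ and $160\le B$.
If $k^2>2\alpha n$, then all sequences in the construction are permutations.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:columns}}\label{sec:columns}

In this section, $h\ge1$ denotes an arbitrary height.
For a set $S$ of columns and a choice $J$ of all hidden scales, we define the \emph{exposed} nodes from the bottom up.
A leaf is exposed if it belongs to $S$.
An internal node $u$ is exposed if it has exposed children $uc$ and $uc'$ such that $c$ and $c'$ split at scale $J(u)$.
The set of exposed nodes can only grow when $S$ grows.
The \emph{trace} of $(S,J)$ consists of the set of exposed nodes and the values $J(u)$ for the exposed internal nodes $u$.

We first show that the columns in $S$ carry no information about $J$ beyond the trace.

\begin{lemma}\label{lem:trace}
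Fix $S$.
The conditional distribution of $(X_x)_{x\in S}$ given $J$ is determined by $z$ and the trace of $(S,J)$.
If the root is not exposed, then it is determined by the trace alone.
\end{lemma}
\begin{proof}
Fix $J$.
For each internal node $u$, exposed or not, let $Y_u$ be the list of the states of its exposed children.
The states of the columns in $S$ are among the entries of these lists.
We process the internal nodes in order of depth.
For each $u$, we determine the distribution of $Y_u$ conditioned on all shifts at the previously processed nodes.
This conditioning fixes $X_u$ and all previous lists, while the shifts at $u$ remain independent and uniform.

Suppose that $u$ is exposed.
Then the distribution of $Y_u$ is determined by $X_u$, $J(u)$, and the set of exposed children of $u$.
The last two are part of the trace.
The state $X_u$ is $z$ if $u$ is the root, and otherwise it is an entry of a previous list.

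Suppose that $u$ is not exposed.
We claim that $Y_u$ is distributed as if Line~\ref{line:e} of Algorithm~\ref{alg:matrix} always set $e=1$ at $u$.
Indeed, consider a triple $(p,j,y)$ for which $e=0$.
Then $j=J(u)$.
Because $u$ is not exposed, all exposed children $uc$ with $\blk_j(c)=y$ have the same segment $\seg_j(c)=\sigma$.
On these children, the rule with $e=0$ and shift $s$ gives the same bits as the rule with $e=1$ and shift $(s+\sigma)\bmod b$.
The latter shift is also uniform, and different triples use independent shifts, which proves the claim.
Thus, the distribution of $Y_u$ depends only on the set of exposed children.

In both cases, the conditional distribution of $Y_u$ is a function of the trace and the previous lists, and it involves $z$ only if $u$ is the root and is exposed.
Multiplying these conditional probabilities proves the lemma.
\end{proof}

Next, we consider a game in which the matrix plays no role.
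The hidden scales $J$ are sampled as in Algorithm~\ref{alg:matrix}.
A player picks at most $q$ columns one at a time.
After each pick, the player is told the trace of $(S,J)$, where $S$ is the set of columns picked so far.

\begin{lemma}\label{lem:game}
For any randomized player, the root is exposed at the end of the game with probability at most $q(2/g)^h$.
\end{lemma}
\begin{proof}
We may assume that the player is deterministic.
For an internal node $u$, let $R_u$ be the number of its exposed children at the end of the game.
We prove that
\begin{align}
    \Pr[u\text{ is exposed at the end}]\le\frac2g\cdot\mathbb E[R_u].\label{eq:node}
\end{align}

Condition on the hidden scales of all nodes other than $u$.
We say that a scale $j$ is \emph{tested} once $u$ has exposed children $uc$ and $uc'$ such that $c$ and $c'$ split at scale $j$.
Then $u$ is exposed exactly when $J(u)$ is tested.
The number of tested scales is at most the number of exposed children.
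To see this, form the trie of the base-$b$ representations of these children.
It has a branching node for every tested scale, and a tree with $r\ge1$ leaves has at most $r-1$ branching nodes.

For a given $S$, the set of tested scales does not depend on $J(u)$, and the trace is the same for all untested values of $J(u)$.
Consider the \emph{reference run}, in which the player is always given this common trace, and which we stop if all $g$ scales become tested.
Let $j_1,\dots,j_m$ be the scales tested in the reference run, in order of time and with ties broken arbitrarily.

If $J(u)=j_i$, then the actual run makes the same picks as the reference run up to and including the pick that tests $j_i$.
In this case, $u$ becomes exposed and $R_u\ge i$.
If $J(u)$ is none of $j_1,\dots,j_m$, then the two runs coincide, so $u$ is never exposed and $R_u\ge m$.
Therefore, $u$ becomes exposed with conditional probability $m/g$, whereas the conditional expectation of $R_u$ is at least
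\[
    \frac1g\Bigl(\sum_{i=1}^m i+(g-m)m\Bigr)=m-\frac{m(m-1)}{2g}\ge\frac m2.
\]
This proves~\eqref{eq:node}.

Summing~\eqref{eq:node} over the nodes at depth $i$ shows that the expected number of exposed nodes at depth $i$ is at most $2/g$ times that at depth $i+1$.
Since at most $q$ leaves are exposed, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:columns}]
An exposed internal node has at least two exposed children.
Hence, if $|S|<2^h$, then the root is not exposed for any $J$, and (a) follows from Lemma~\ref{lem:trace}.

For (b), we may fix the random bits of the algorithm.
Let $\mathcal E$ be the event that the root is exposed by the set of all columns that the algorithm queries.
Consider a complete transcript, that is, a list of queries and answers consistent with the algorithm, and let $S$ be its set of queries.
Given $J$, the probability of this transcript is the probability that $(X_x)_{x\in S}$ equals the listed answers.
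By Lemma~\ref{lem:trace}, this probability is the same for $z=0$ and $z=1$ whenever $(S,J)$ does not expose the root.
Summing over such transcripts and over $J$, we see that neither $\Pr[\mathcal E]$ nor the probability of accepting outside $\mathcal E$ depends on $z$.
Thus, the advantage is at most $\Pr[\mathcal E]$.

To bound $\Pr[\mathcal E]$, we take $z=0$ and let a player of the game simulate the algorithm.
When the algorithm queries a column, the player picks it and receives the new trace.
By Lemma~\ref{lem:trace}, this trace determines the joint distribution, given $J$, of the states of all columns picked so far.
Hence, the player can sample the state of the new column from its correct conditional distribution given $J$ and the previous answers.
The hidden scales and the transcript then have the same joint distribution as in an actual run.
Lemma~\ref{lem:game} gives $\Pr[\mathcal E]\le q(2/g)^h$.
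\end{proof}

\section{Applications}\label{sec:applications}

In this section, we apply Theorem~\ref{thm:main} with two choices of parameters.
As before, we write $B=gb$ and $d=\lceil\log(2h+1)\rceil$.
The conclusion of the theorem reads
\begin{align}
    \log\bigl(\lambda\cdot Q(n,k,\alpha)\bigr)\ge h\log(g/2)-(2d+2)\log B.\label{eq:log}
\end{align}

\subsection{Moderately Small Density}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\ell=\log n$, $L=\log(1/\lambda)$, and $\rho=(1-\beta)/(1+\gamma)$.
We have $C\log\ell\le L\le\ell^\beta$, and we may assume that $\epsilon<\rho$.
We set
\[
    g=\lfloor\ell^{1-\beta}/4\rfloor,\qquad b=\lceil40\ell^{\beta+\gamma}\rceil,\qquad h=\Bigl\lfloor\frac{L-1}{\log B}\Bigr\rfloor.
\]
Then $\log(g/2)=(1-\beta)\log\ell+O(1)$ and $\log B=(1+\gamma)\log\ell+O(1)$.
Hence, for sufficiently large $n$, we have $g\ge2$ and
\[
    \frac{\log(g/2)}{\log B}\ge\rho-\frac\epsilon2,\qquad h\ge\frac C{2(1+\gamma)}-1.
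\]
Since $d=O(\log h)$, we can choose $C$ so that the latter bound implies $h\ge6$ and $(2d+4)/(h+2)\le\epsilon/2$.

We now check the remaining assumptions of Theorem~\ref{thm:main}.
We have $b\ge40\alpha h$ because $h\le\ell^\beta$, and we have $2B^h\le2^L=n/k$ by the definition of $h$.
For sufficiently large $n$, we also have
\[
    ((g+1)h+1)\log b\le2gh\log B\le2gL\le\frac\ell2\le\ell-L=\log k.
\]
Finally, $k^2>2\alpha n$ because $k=n^{1-o(1)}$.

Therefore, \eqref{eq:log} holds even on permutations, and its right-hand side is at least
\[
    (h+2)\log(g/2)-(2d+4)\log B\ge(\rho-\epsilon)(h+2)\log B\ge(\rho-\epsilon)L,
\]
where the last inequality uses $L-1<(h+1)\log B$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polylog}]
Suppose that such an algorithm makes at most $\lambda^{-(2-\epsilon)}(\log n)^t$ queries for a constant $t$ and all large $n$.
Choose the constants in Theorem~\ref{thm:dense} so that its exponent is at least $2-\epsilon/2$.
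Let $C'>\max\{C,2t/\epsilon\}$ be a constant, and let $k=\lfloor n/(\log n)^{C'}\rfloor$.
The approximation ratio is then $\lambda^{-o(1)}=(\log n)^{o(1)}$, so Theorem~\ref{thm:dense} applies for sufficiently large $n$.
It yields $(\log n)^t\ge\lambda^{-\epsilon/2}\ge(\log n)^{C'\epsilon/2}$, which contradicts the choice of $C'$.
\end{proof}

\subsection{Polynomially Small Density}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $\mu=\log m$, and set
\[
    g=4,\qquad b=\lceil40\alpha\mu\rceil,\qquad h=\Bigl\lfloor\frac\mu{6\log b}\Bigr\rfloor.
\]
For sufficiently large $m$, the assumption on $\alpha$ gives
\[
    \log B\le\frac2{15}\sqrt{\frac\mu{\log\mu}},\qquad
    h\ge\frac\mu{7\log b}\ge\sqrt{\mu\log\mu}\ge6,\qquad
    2d+2\le3\log\mu.
\]
We have $b\ge40\alpha h$ because $h\le\mu$.
Moreover, both $b^{5h+1}$ and $2(4b)^h$ are at most $b^{6h}\le m$.
Hence, Theorem~\ref{thm:main} applies.
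Since $\log(g/2)=1$ and $(2d+2)\log B\le\frac25\sqrt{\mu\log\mu}\le h/2$, the right-hand side of~\eqref{eq:log} is at least
\[
    \frac h2\ge\frac\mu{14\log b}\ge\frac\mu{15\log(\alpha\mu)},
\]
where the last inequality holds for sufficiently large $m$ because $b\le41\alpha\mu$.
\end{proof}

\end{document}
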